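\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ol}{\overline}

\newtheorem{Mainthm}{Theorem}
\newtheorem{Maincor}[Mainthm]{Corollary}
\newtheorem*{MainAgain}{Theorem \ref{thm:Main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
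\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{On the isomorphisms between groups of germs of homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Rubin's reconstruction theorem for groups of germs: every abstract isomorphism between two sufficiently rich groups of germs of homeomorphisms is the conjugation by a germ of homeomorphism. We deduce that the group of germs of $C^r$ diffeomorphisms of $(\RR^n,0)$ determines $n$ and $r$, and that it has outer automorphisms if and only if $r=1$. We also determine the automorphisms of the group of symplectic germs, and show that the group $\Diff^r(M)/\Diff^r_c(M)$ determines an open manifold $M$ outside of a compact set.
\end{abstract}

\maketitle

\section{Introduction}\label{section:Introduction}

When a group $G$ acts by homeomorphisms on a space $\X$, the stabiliser $\St_G(o)$ of a point $o$ is built from two pieces: the subgroup $\St_G^0(o)$ of elements that are trivial near $o$, and the \emph{group of germs} $\St_G(o)/\St^0_G(o)$. Francoeur \cite{Francoeur} showed that, for minimal actions on first-countable Hausdorff spaces whose rigid stabilisers act locally minimally, the first piece is the same at every point, up to isomorphism. He also showed that, when $\X$ is compact, the second piece is an invariant of the abstract group $\St_G(o)$. This paper asks how much the second piece knows about the point. It may know very little, as in Thompson's group $F$, where it is always abelian. We will see that as soon as it is large enough, it determines both the space and the action near $o$.

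We need a few definitions. A \emph{pointed space} is a locally compact metrisable space $\X$ with a non-isolated point $o$, such that $\X\setminus\{o\}$ is locally connected and has no isolated points. The basic examples are $\RR^n$ with the origin, and the one-point compactification of an open manifold with the point at infinity. All base points will be denoted by $o$, and a \emph{germ of homeomorphism} is the germ at $o$ of a homeomorphism between neighbourhoods of base points that sends $o$ to $o$. The \emph{support} $\supp(g)$ of such a germ $g$ from $\X$ to itself is the germ of the interior of the closure, in $\X\setminus\{o\}$, of the set of points moved by $g$. A \emph{null sequence} is a sequence of distinct points of $\X\setminus\{o\}$ converging to $o$, and ``almost all'' means all but finitely many.

Let $\Gamma$ be a group of germs of homeomorphisms of $\X$. We call $\Gamma$ \emph{flexible} if the following two conditions hold.
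\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The germ of every regular open subset of $\X\setminus\{o\}$ is the support of an element of $\Gamma$.
\item\label{F2} For every null sequence $(x_k)$ and every open set $U$ containing it, there are neighbourhoods $V_k$ of $x_k$ with the following property: for any choice of points $y_k\in V_k$, some $g\in\Gamma$ is trivial outside of $U$ and satisfies $g(x_k)=y_k$ for almost all $k$.
\end{enumerate}
Condition \ref{F2} is a version for sequences of the local minimality of rigid stabilisers. Given a finite subset $\Sigma\subseteq\Gamma$ and representatives of its elements, a \emph{$\Sigma$-path} is a sequence of points $(x_j)_{j\geq0}$ with $x_{j+1}=\sigma_j(x_j)$ and $\sigma_j\in\Sigma$. We call $\Gamma$ \emph{attracting} if there is a finite $\Sigma\subseteq\Gamma$ such that, for every neighbourhood $U$ of $o$, every point close enough to $o$ is the start of a $\Sigma$-path that stays in $U$ and converges to $o$. For instance, a group containing a contraction is attracting. Both properties pass to larger groups.

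We can now state the main theorem.

\begin{Mainthm}\label{thm:Main}
Let $\Gamma$ and $\Delta$ be flexible groups of germs of homeomorphisms of pointed spaces $\X$ and $\Y$, and suppose that $\Gamma$ is attracting. Then, for every isomorphism $\varphi\colon\Gamma\to\Delta$, there is a unique germ of homeomorphism $h$ from $\X$ to $\Y$ such that $\varphi(g)=hgh^{-1}$ for all $g\in\Gamma$.
\end{Mainthm}

From it we obtain local forms of the theorems of Whittaker \cite{Whittaker} and Filipkiewicz \cite{Filipkiewicz}, by which a manifold is determined by its group of homeomorphisms or of diffeomorphisms. Below, $r,s\in\NN\cup\{\infty\}$, a $C^0$ diffeomorphism is a homeomorphism, and $\Diff^r(\RR^n,0)$ is the group of germs of $C^r$ diffeomorphisms of $\RR^n$ fixing the origin.

\begin{Maincor}\label{cor:Diff}
Let $n,m\geq1$ and let $\varphi\colon\Diff^r(\RR^n,0)\to\Diff^s(\RR^m,0)$ be an isomorphism. Then $n=m$ and $r=s$. If $r\neq1$, then $\varphi$ is an inner automorphism. If $r=1$, then $\varphi$ is the conjugation by a germ of homeomorphism that is a $C^1$ diffeomorphism away from the origin, and it need not be inner.
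\end{Maincor}

Manifolds are assumed to be second countable, without boundary, and smooth unless the regularity under consideration is $0$. We write $\Diff^r_c(M)$ for the group of compactly supported $C^r$ diffeomorphisms of $M$.

\begin{Maincor}\label{cor:Ends}
Let $M$ and $N$ be connected non-compact manifolds, and let
\[\varphi\colon\Diff^r(M)/\Diff^r_c(M)\to\Diff^s(N)/\Diff^s_c(N)\]
be an isomorphism. Then $r=s$, and $\varphi$ is the conjugation by a $C^r$ diffeomorphism between neighbourhoods of infinity in $M$ and $N$.
\end{Maincor}

Theorem \ref{thm:Main} is modelled on Rubin's theorem \cite{Rubin89,Rubin96}, but the latter does not apply, because a germ does not act on any point other than $o$. A group of germs does act on the \v{C}ech--Stone remainder of a punctured neighbourhood of $o$. However, under the continuum hypothesis, the remainder of an open manifold has homeomorphisms that do not come from the manifold \cite{Vignati}. Nor can one rely on automatic continuity: Mann \cite{Mann} showed that the group of orientation-preserving germs of homeomorphisms of $(\RR^n,0)$ has no non-trivial homomorphism to a separable group.

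The closest earlier results that we know of are in dimension zero or one. Alperin, Covington and Macpherson \cite{ACM} computed the automorphisms of the symmetric group of $\NN$ modulo finitary permutations. Giraudet and Truss \cite{GiraudetTruss} recovered the tail of a doubly homogeneous chain of countable cofinality, such as $\RR$, from the group of germs at $+\infty$ of its automorphisms; this is the one-sided form of the case $n=1$, $r=0$. Cerveau and D\'eserti \cite{CerveauDeserti} described the automorphisms of the groups of holomorphic and of formal germs of $(\mathbb{C},0)$, which are not flexible.

Theorem \ref{thm:Main} is proved in Section \ref{section:Proofs}. The first step, which recovers germs of regular open sets, is Rubin's. We then use connectedness to recover null sequences, and $\Sigma$-paths to pass from sequences to points. Section \ref{section:Examples} contains the proofs of the two corollaries, a local form of Banyaga's theorem \cite{Banyaga} on symplectomorphisms, and an example showing the role of the assumption that $\Gamma$ is attracting.

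\section{Isomorphisms between groups of germs}\label{section:Proofs}

In this section, $\Gamma$, $\Delta$ and $\varphi$ are as in Theorem \ref{thm:Main}. Up to Lemma \ref{lemma:Sequences} we only use flexibility, so these first results also hold for $\varphi^{-1}$.

Unless stated otherwise, sets are subsets of $\X\setminus\{o\}$ or $\Y\setminus\{o\}$, and closures and boundaries are taken in these spaces. A set is \emph{negligible} if it does not accumulate at $o$. We identify a null sequence with its set of points, and write $=^*$ for equality up to a finite set.

Let $\B(\X)$ be the Boolean algebra of germs at $o$ of regular open sets. The complement of $W$ in this algebra is the germ $\neg W$ of the complement of $\ol W$. We use the same letter for a germ and a representative whenever the choice is irrelevant. For $W\in\B(\X)$, let
\[\Gamma_W=\{g\in\Gamma\mid\supp(g)\leq W\}.\]
This is the group of elements of $\Gamma$ that fix, near $o$, every point outside of $W$.

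A \emph{string} is a union $U=\bigcup_kU_k$ of infinitely many connected regular open sets, called its \emph{cells}, which converge to $o$, have non-empty boundaries, and have pairwise disjoint compact closures. Any union of cells is regular open. Every null sequence $(x_k)$ lies in a string with $x_k\in U_k$ and with cells as small as we like. In particular, every non-zero element of $\B(\X)$ contains a string. The image of a string under a germ of homeomorphism is, near $o$, a string.

Recall that a group of homeomorphisms is \emph{micro-supported} if every non-empty open set has a non-trivial rigid stabiliser. We will use the following result of Rubin \cite{Rubin96}, in the form given in \cite[Proposition 2.1]{BEM}: \emph{an isomorphism $\varphi$ between micro-supported groups of homeomorphisms of Hausdorff spaces maps the rigid stabiliser of the support of $f$ onto the rigid stabiliser of the support of $\varphi(f)$, for every $f$.} Here too, the support is the interior of the closure of the set of moved points.

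\begin{lemma}\label{lemma:Boolean}
There is an isomorphism of Boolean algebras $\Psi\colon\B(\X)\to\B(\Y)$ such that $\Psi(gW)=\varphi(g)\Psi(W)$ and $\varphi(\Gamma_W)=\Delta_{\Psi W}$ for all $g\in\Gamma$ and $W\in\B(\X)$.
\end{lemma}
\begin{proof}
A germ of homeomorphism $g$ fixes every element of $\B(\X)$ below $\neg\supp(g)$. If $0\neq W\leq\supp(g)$, then $W$ contains a null sequence disjoint from its image under $g$, and hence a string $U$ with $gU\wedge U=0$. Therefore, $\Gamma$ acts faithfully on the Stone space of $\B(\X)$, and the support of $g$ for this action is the clopen set defined by $\supp(g)$. By \ref{F1}, this action is micro-supported. The same holds for $\Delta$, so Rubin's result gives $\varphi(\Gamma_{\supp(f)})=\Delta_{\supp(\varphi(f))}$ for all $f\in\Gamma$.

By \ref{F1}, every element of $\B(\X)$ is a support, and $W_1\leq W_2$ if and only if $\Gamma_{W_1}\leq\Gamma_{W_2}$; likewise in $\Y$. Thus $\Psi(\supp(f))=\supp(\varphi(f))$ is a well-defined isomorphism of ordered sets, and it has the required properties.
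\end{proof}

Our first aim is to show that $\Psi$ respects connected components. For $S\leq W$ in $\B(\X)$, say that $S$ is \emph{split} in $W$ if $W\cap\partial S$ is negligible. A union of components of $W$ is regular open and split in $W$. If $W$ is contained in a string, the converse holds: a split $S$ coincides with a union of components of $W$ in almost every cell.

\begin{lemma}\label{lemma:Invariant}
If $S\leq W$ is invariant under $\Gamma_W$, then it is split in $W$. The converse holds when $W$ is a string.
\end{lemma}
\begin{proof}
Suppose that $W\cap\partial S$ contains a null sequence $(x_k)$. Since $\partial S$ is nowhere dense, \ref{F2} provides $g\in\Gamma_W$ with $g(x_k)\notin\partial S$ for almost all $k$. Hence $gS\neq S$.

Now let $W=\bigcup_kW_k$ be a string and let $g\in\Gamma_W$. For large $k$, the connected set $g(W_k)$ lies in some cell $W_l$. As $g$ fixes the non-empty set $\partial W_k$, we have $l=k$. The same applies to $g^{-1}$, so $g$ preserves almost every cell, and therefore every split $S$.
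\end{proof}

The next lemma adapts the argument by which Rubin recognises convergent ultrafilters.

\begin{lemma}\label{lemma:Trap}
Let $D$ be a null sequence contained in a regular open set $W$ of $\X$. There is a string $C\leq\Psi W$ in $\Y$ such that $\Psi^{-1}C$ contains infinitely many points of $D$.
\end{lemma}
\begin{proof}
Apply \ref{F2} to $D$ and $W$, and shrink the sets $V_k$ so that they form a string $V\subseteq W$. Choose a string $C_0\leq\Psi V$. Then $\Psi^{-1}C_0$ meets infinitely many $V_k$, so some $g\in\Gamma_W$ sends infinitely many points of $D$ into $\Psi^{-1}C_0$. Take $C=\varphi(g)^{-1}C_0$.
\end{proof}

\begin{lemma}\label{lemma:Split}
Let $S\leq W$ in $\B(\X)$. Then $S$ is split in $W$ if and only if $\Psi S$ is split in $\Psi W$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to rule out that $\Psi S$ is split in $\Psi W$ while $W\cap\partial S$ contains a null sequence $D$. Let $C$ be given by Lemma \ref{lemma:Trap}, and set $W_1=\Psi^{-1}C$. The germ $\Psi S\wedge C$ is split in the string $C$, so it is invariant under $\Delta_C$. Hence $S\wedge W_1$ is invariant under $\Gamma_{W_1}$, and so it is split in $W_1$. This means that $W_1\cap\partial S$ is negligible, although it contains infinitely many points of $D$.
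\end{proof}

There is no evident reason why the images under $\Psi$ of the neighbourhoods of a null sequence should close in on any actual points of $\Y$. To find such points, we approach the sequence along chains of connected sets, which can be followed one step at a time in $\Y$.

Let $(x_k)$ be a null sequence and let $U$ be a string with $x_k\in U_k$. A locally compact, locally connected metrisable space is locally arcwise connected, so $U_k$ contains an arc ending at $x_k$. Cut this arc into consecutive subarcs converging to $x_k$, and thicken them slightly. We obtain connected regular open sets $B_{k,j}$, for $j\geq0$, with closures in $U_k\setminus\{x_k\}$, such that
\begin{enumerate}[label=(\roman*)]
\item $B_{k,j}$ converges to $x_k$ as $j\to\infty$,
\item $B_{k,j}$ meets $B_{k,j+1}$,
\item $B_{k,j}$ and $B_{k,l}$ have disjoint closures if $|j-l|\geq2$.
\end{enumerate}
We call these sets \emph{links}, and give $B_{k,j}$ the \emph{colour} $j\in\ZZ/3\ZZ$. Any union of links of a single colour is regular open and has these links as its components. Indeed, the only thing to check is that $x_k$ is not interior to its closure, and this holds because $x_k$ has arbitrarily small connected neighbourhoods.

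\begin{lemma}\label{lemma:Chain}
For every null sequence $D$ in $\X$, there is a null sequence $D'$ in $\Y$ such that, for every regular open set $P$,
\[\ol P\cap D\text{ is finite}\quad\Longrightarrow\quad\Psi P\cap D'\text{ is finite}.\]
\end{lemma}
\begin{proof}
We may replace $D=(x_k)$ by a subsequence. By Lemma \ref{lemma:Trap}, we can therefore assume that $D\subseteq\Psi^{-1}C$ for a string $C=\bigcup_iC_i$ in $\Y$. Choose a string $U\subseteq\Psi^{-1}C$ around $D$ and links $B_{k,j}\subseteq U_k$ as above. Let $E_c$ be the union of the links of colour $c$, and let $E'_c\subseteq C$ be a regular open set representing $\Psi E_c$.

Call the components of $E'_c$ the links of colour $c$ in $\Y$. Each of them lies in a cell of $C$. By Lemma \ref{lemma:Split}, $\Psi$ matches the germs of unions of links of colour $c$ in $\X$ with the germs of unions of links of colour $c$ in $\Y$. In both spaces, a \emph{successor} of a link of colour $c$ is a link of colour $c+1$ that meets it. In $\X$, every link has exactly one successor.

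We claim that the same is true of every link in $C_i$, for almost all $i$. Suppose first that infinitely many cells contain a link without a successor. We can take these links of the same colour $c$. Their union $Q$ is non-zero and satisfies $Q\wedge E'_{c+1}=0$. Then $\Psi^{-1}Q$ is a non-zero union of links of colour $c$ with $\Psi^{-1}Q\wedge E_{c+1}=0$, which is impossible.

Suppose next that infinitely many cells $C_i$ contain a link $b_i$ of colour $c$ with two distinct successors $b_i^1$ and $b_i^2$. For $\nu=1,2$, set $Q^\nu=\bigcup_ib_i^\nu$, and let $P^\nu$ be the union of the links of colour $c$ in $\X$ whose successor lies in $\Psi^{-1}Q^\nu$. As $Q^1\wedge Q^2=0$, we have $P^1\wedge P^2=0$. Moreover, $E_c\wedge\Psi^{-1}Q^\nu\leq P^\nu$, so $E'_c\wedge Q^\nu\leq\Psi P^\nu$. Hence almost every $b_i$ meets both $\Psi P^1$ and $\Psi P^2$. These are unions of links of colour $c$, so both contain almost every $b_i$, contradicting $\Psi P^1\wedge\Psi P^2=0$. The claim follows.

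Since $E'_0\neq0$, there is an infinite set $I$ of indices $i$ such that $C_i$ contains a link $b_{i,0}$ and satisfies the claim. Let $b_{i,j+1}$ be the successor of $b_{i,j}$. Pick a point in each $b_{i,j}$, and let $z_i\in\ol{C_i}$ be a cluster point of these points as $j\to\infty$. We will show that $D'=\{z_i\mid i\in I\}$ has the required property.

In either space, consider triples $Q=(Q_c)_{c\in\ZZ/3\ZZ}$, where $Q_c$ is a union of links of colour $c$. Call $Q$ \emph{stable} if, in almost every cell, the successor of each link of $Q$ belongs to $Q$. In $\X$, this is equivalent to $Q_c\wedge E_{c+1}\leq Q_{c+1}$ for all $c$, and in $\Y$ to the same condition with $E'_{c+1}$. Thus $\Psi$ and $\Psi^{-1}$ preserve stability.

Let $P$ be such that $\ol P\cap D$ is finite. For almost all $k$, there is $f(k)$ such that $B_{k,j}$ is disjoint from $P$ for $j\geq f(k)$. These links form a stable triple $T$. Every non-zero stable triple in $\X$ shares a link with $T$ in infinitely many cells. Hence every non-zero stable triple $Q$ in $\Y$ satisfies $Q_c\wedge\Psi T_c\neq0$ for some $c$.

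If there were infinitely many $i\in I$ for which no $b_{i,j}$ belongs to $\Psi T$, the links $b_{i,j}$ with these indices $i$ would form a stable triple violating this conclusion. So, for almost all $i\in I$, some $b_{i,j}$ belongs to $\Psi T$, and by stability so do all the following ones. Since $\Psi T_c\wedge\Psi P=0$ for all $c$ and $\Psi P$ is open, we get $z_i\notin\Psi P$ for almost all $i$.
\end{proof}

\begin{prop}\label{prop:Contact}
Let $T_1,\dots,T_m\in\B(\X)$. Then $\bigcap_j\ol{T_j}$ is negligible if and only if $\bigcap_j\ol{\Psi T_j}$ is negligible.
\end{prop}
\begin{proof}
Let $D$ be a null sequence in $\bigcap_j\ol{T_j}$, and let $D'$ be given by Lemma \ref{lemma:Chain}. By symmetry, it is enough to prove that $\ol{\Psi T}$ contains almost all of $D'$ for each $T=T_j$.

Suppose that $\neg\Psi T$ contains a subsequence $(z_i)$ of $D'$. Apply \ref{F2} to $(z_i)$ and $\neg\Psi T$, and shrink the resulting sets $V_i$ so that they form a string $V$. As $D$ is closed and nowhere dense, there is a string $P\leq\Psi^{-1}V$ whose closure misses $D$. The set $\Psi P$ meets infinitely many $V_i$, so there is $g\in\Gamma_{\neg T}$ such that $\varphi(g)(z_i)\in\Psi P$ for infinitely many $i$. In other words, $\Psi(g^{-1}P)\cap D'$ is infinite. On the other hand, $g$ fixes every point of $\ol T$ near $o$, and hence almost every point of $D$. The closure of $g^{-1}P$ therefore contains only finitely many points of $D$, in contradiction with the choice of $D'$.
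\end{proof}

With this proposition, we can transport null sequences, at least as germs of sets.

\begin{lemma}\label{lemma:Sequences}
There is an inclusion-preserving bijection $\psi$, with inclusion-preserving inverse, from the germs of null sequences in $\X$ to those in $\Y$, such that $\psi(gD)=\varphi(g)\psi(D)$ for all $g\in\Gamma$. Moreover, for $T\in\B(\X)$, almost all of $D$ lies in $\ol T$ if and only if almost all of $\psi(D)$ lies in $\ol{\Psi T}$.
\end{lemma}
\begin{proof}
Let $\LL(\X)$ be the set of germs of finite intersections of closures of regular open sets, ordered by inclusion. For $Z\in\LL(\X)$, we have $Z\leq\ol T$ if and only if $\ol R\cap Z$ is negligible for every $R\in\B(\X)$ such that $\ol R\cap\ol T$ is negligible. Indeed, a null sequence in $Z\setminus\ol T$ lies in a string $R$ whose closure misses $\ol T$. By Proposition \ref{prop:Contact}, the formula
\[\psi\Big(\bigcap_j\ol{T_j}\Big)=\bigcap_j\ol{\Psi T_j}\]
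therefore defines an equivariant isomorphism of ordered sets $\LL(\X)\to\LL(\Y)$.

Every null sequence belongs to $\LL(\X)$, being the intersection of the closures of $\bigcup_{k,j}B_{k,6j}$ and $\bigcup_{k,j}B_{k,6j+3}$. It remains to recognise null sequences from the order. We claim that a non-zero $Z\in\LL(\X)$ is the germ of a null sequence if and only if, for every $Z_1\leq Z$ in $\LL(\X)$, there is $Z_2\in\LL(\X)$ such that $Z_1\wedge Z_2=0$ and every non-zero $Z_3\leq Z$ in $\LL(\X)$ has non-zero meet with $Z_1$ or with $Z_2$.

If $Z$ is a null sequence, take $Z_2=Z\setminus Z_1$. If it is not, then by local compactness there is a null sequence $Z_1$ of non-isolated points of $Z$. Given $Z_2$ with $Z_1\wedge Z_2=0$, almost every point of $Z_1$ is a limit of points of $Z\setminus(Z_1\cup Z_2)$. Such points form a null sequence $Z_3$ violating the condition.
\end{proof}

We also set $\psi(A)=^*\emptyset$ for $A$ finite. For each null sequence $D$, the map $\psi$ then induces an isomorphism between the Boolean algebras of subsets of $D$ and of $\psi(D)$, modulo finite sets. Such an isomorphism need not, in general, come from a map between the sets. To prove that ours does, we use the assumption that $\Gamma$ is attracting; the next lemma is in the spirit of the results of \cite{ACM}.

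Fix $\Sigma$ as in the definition of an attracting group. For each $x\neq o$ near $o$, choose a $\Sigma$-path $\rho_x$ that starts at $x$ and converges to $o$, in such a way that the whole set $\rho_x$ converges to $o$ as $x\to o$. By erasing loops, we may assume that $\rho_x$ has no repetitions. If $D$ is a null sequence of such points, then $\bigcup_{x\in D}\rho_x$ is again a null sequence.

\begin{lemma}\label{lemma:Rays}
For every null sequence $D$ in $\X$, there is an injective map $h_D$ from a cofinite subset of $D$ to $\Y\setminus\{o\}$ such that $\psi(A)=^*h_D(A)$ for all $A\subseteq D$.
\end{lemma}
\begin{proof}
By equivariance, we may replace $D$ by $gD$ for any $g\in\Gamma$, and we may discard finitely many points. The equivalence relation generated by $x\sim\sigma(x)$, for $\sigma\in\Sigma$, has countable classes, whereas non-empty open sets are uncountable. By \ref{F2}, we can thus assume that the points $x_k$ of $D$ lie in distinct classes. The paths $R_k=\rho_{x_k}$ are then pairwise disjoint. Write $R=\bigcup_kR_k$, and $R_K=\bigcup_{k\in K}R_k$ for $K\subseteq\NN$.

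Let $\theta\colon R\to R$ send each point to the next one on its path, and choose a partition $R=\bigsqcup_{\sigma\in\Sigma}R^\sigma$ such that $\theta=\sigma$ on $R^\sigma$. Let $R'$ be a null sequence representing $\psi(R)$. Up to finite sets, the sets $\psi(R^\sigma)$ partition $R'$, and the sets $\varphi(\sigma)\psi(R^\sigma)=\psi(\theta R^\sigma)$ partition $R'\setminus\psi(D)$. Hence the maps $\varphi(\sigma)$ can be assembled into an injective map $\theta'$ from a cofinite subset of $R'$ to $R'$, such that
\[R'\setminus\theta'(R')=^*\psi(D)\qquad\text{and}\qquad\psi(\theta A)=^*\theta'(\psi A)\quad\text{for all }A\subseteq R.\]

Call $A\subseteq R$ \emph{saturated} if only finitely many pairs $(p,\theta p)$ have exactly one member in $A$, or equivalently if $\theta(A)=^*A\cap\theta(R)$. Define saturated subsets of $R'$ in the same way, using $\theta'$. Then $\psi$ matches the saturated sets of $R$ and of $R'$. Up to finite sets, the saturated subsets of $R$ are the sets $R_K$, and the minimal infinite ones are the paths $R_k$.

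The points of $R'\setminus\theta'(R')$ have pairwise disjoint forward orbits under $\theta'$, without repetitions, and only finitely many of these orbits terminate. Let $D'=^*\psi(D)$ be the set of those $y\in R'\setminus\theta'(R')$ whose forward orbit $R'_y$ is infinite. Each $R'_y$ is a minimal infinite saturated set, up to finite sets. Hence $R'_y=^*\psi(R_{k(y)})$ for some index $k(y)$, and $y\mapsto k(y)$ is injective.

Let $K\subseteq\NN$. The set $\psi(R_K)$ contains almost all of $R'_y$ if $k(y)\in K$, and only finitely many points of $R'_y$ otherwise. Since $\psi(R_K)$ is saturated, almost every orbit $R'_y$ is either entirely contained in it or disjoint from it. Consequently,
\[\psi(\{x_k\mid k\in K\})=^*\psi(R_K)\cap D'=^*\{y\in D'\mid k(y)\in K\}.\]
Taking for $K$ the set of indices that are not of the form $k(y)$, we see that this set is finite. We can therefore define $h_D(x_{k(y)})=y$.
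\end{proof}

The map $h_D$ is unique up to finitely many values. Indeed, if two injective maps differ at infinitely many points, one can construct by induction an infinite set on which they have disjoint images. It follows that, for every null sequence $D_1\subseteq D$ and every $g\in\Gamma$,
\begin{equation}\label{eq:Coherence}
h_{D_1}(x)=h_D(x)\quad\text{and}\quad h_{gD_1}(gx)=\varphi(g)h_D(x)\qquad\text{for almost all }x\in D_1.
\end{equation}
It remains to glue these maps together. For ease of reference, we repeat the statement to be proved.

\begin{MainAgain}
Let $\Gamma$ and $\Delta$ be flexible groups of germs of homeomorphisms of pointed spaces $\X$ and $\Y$, and suppose that $\Gamma$ is attracting. Then, for every isomorphism $\varphi\colon\Gamma\to\Delta$, there is a unique germ of homeomorphism $h$ from $\X$ to $\Y$ such that $\varphi(g)=hgh^{-1}$ for all $g\in\Gamma$.
\end{MainAgain}
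\begin{proof}
For each $\sigma\in\Sigma$, fix an injective representative $\tilde\sigma$ of $\varphi(\sigma)$. Given $x$ near $o$, write $\rho_x=(x_j)_{j\geq0}$ with $x_{j+1}=\sigma_j(x_j)$. A \emph{lift} of $\rho_x$ is a sequence $(y_j)_{j\geq0}$ in $\Y$ such that $y_{j+1}=\tilde\sigma_j(y_j)$ for all $j$, and $y_j=h_{\rho_x}(x_j)$ for almost all $j$. There is at most one lift, by injectivity. When there is one, we set $h(x)=y_0$.

Let $D$ be a null sequence and let $R=\bigcup_{x\in D}\rho_x$, omitting the finitely many $x$ for which $\rho_x$ is undefined. By \eqref{eq:Coherence}, there is a finite set $F\subseteq R$ such that $h_R(\sigma p)=\tilde\sigma h_R(p)$ whenever $p\in R\setminus F$, $\sigma\in\Sigma$ and $\sigma p\in R$. For almost all $x\in D$, the path $\rho_x$ avoids $F$, and its image under $h_R$ is then a lift. We conclude that
\begin{equation}\label{eq:Glue}
h(x)\text{ is defined and equal to }h_D(x)\text{ for almost all }x\in D.
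\end{equation}

Each of the following statements is a consequence of \eqref{eq:Coherence}, \eqref{eq:Glue} and Lemma \ref{lemma:Sequences}, because its failure would be witnessed by a null sequence.
\begin{enumerate}[label=(\roman*)]
\item The map $h$ is defined and injective on a punctured neighbourhood $N$ of $o$, and $h(x)\to o$ as $x\to o$.
\item\label{item:Onto} The image of every punctured neighbourhood of $o$ contains a punctured neighbourhood of $o$. (A null sequence outside of this image would be of the form $\psi(D)=^*h(D)$.)
\item\label{item:Sets} For each $T\in\B(\X)$, we have $h(T)=\Psi T$ near $o$. (Apply the last assertion of Lemma \ref{lemma:Sequences} to $\neg T$.)
\item For each $g\in\Gamma$, we have $hg=\varphi(g)h$ near $o$.
\end{enumerate}
We restrict $h$ to $N$. Its inverse is defined near $o$ and has the same four properties.

Suppose that $h$ is discontinuous at each point of a null sequence $(x_k)$ in $N$. Choose compact neighbourhoods $M_k\subseteq N$ of $x_k$ that converge to $o$. The sets $h(M_k)$ converge to $o$, and each of them is negligible by \ref{item:Onto} and injectivity. After passing to a subsequence, they have pairwise disjoint closures. Choose a string $V$ with $h(x_k)\in V_k$, whose cells are so small that $V_k$ misses $h(M_l)$ for $l\neq k$ and that $h^{-1}(V_k)$ is not a neighbourhood of $x_k$. By \ref{item:Sets}, for large $k$, the open set $T=\Psi^{-1}V$ contains $x_k$, and
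\[h(T\cap M_k)\subseteq V\cap h(M_k)\subseteq V_k.\]
This is a contradiction. Hence $h$ is continuous near $o$, and by symmetry so is $h^{-1}$. Setting $h(o)=o$, we obtain the desired germ.

Finally, if two germs induce $\varphi$, they differ by a germ of homeomorphism commuting with $\Gamma$. This germ preserves all supports, so it acts trivially on $\B(\X)$ by \ref{F1}. It is therefore trivial, as we saw in the proof of Lemma \ref{lemma:Boolean}.
\end{proof}

\begin{rem}
The proof uses no axiom beyond ZFC. Without the assumption that $\Gamma$ is attracting, the statement fails under the continuum hypothesis; see Proposition \ref{prop:CH}.
\end{rem}

\section{Examples}\label{section:Examples}

We now apply Theorem \ref{thm:Main} to groups of germs on manifolds. We will work with groups containing one of the following \emph{basic groups}:
\begin{enumerate}[label=(\alph*)]
\item\label{case:Flat} the group of \emph{flat} germs of $(\RR^n,0)$, that is, of smooth germs with the same Taylor series as the identity;
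\item\label{case:Symp} the group $\Symp(\RR^{2n},0)$ of smooth germs preserving the standard symplectic form $\omega$;
\item\label{case:Ends} the group $\Diff^r(M)/\Diff^r_c(M)$, for $M$ connected and non-compact, seen as a group of germs at the point at infinity of $\X=M\cup\{o\}$.
\end{enumerate}
An \emph{admissible flow} is the flow of a vector field that is smooth and compactly supported in a chart of $\X\setminus\{o\}$, and that is Hamiltonian in case \ref{case:Symp}. The basic groups have the following \emph{gluing property}. If $\phi^k$ are admissible flows whose sets of non-stationary points are pairwise disjoint, there are $\varepsilon_k>0$ such that $\prod_k\phi^k_{t_k}$ defines an element of the group whenever $|t_k|\leq\varepsilon_k$ for all $k$. Indeed, it suffices to take the $\varepsilon_k$ so small that the partial products and their inverses converge uniformly on $\X$ and, in the smooth cases, in the $C^\infty$ topology on compact subsets of $\RR^n$, $\RR^{2n}$ or $M$.

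\begin{lemma}\label{lemma:Basic}
The basic groups are flexible and attracting.
\end{lemma}
\begin{proof}
A regular open set $W$ contains a countable family of disjoint open coordinate balls whose union is dense in $W$. For each ball, there is an admissible flow whose small non-zero times move a dense subset of the ball and no other point. One can take a constant vector field multiplied by a bump function or, in case \ref{case:Symp}, a radial Hamiltonian. The gluing property gives \ref{F1}.

For \ref{F2}, choose disjoint balls $U_k\subseteq U$ around the points $x_k$, converging to $o$. Let $d$ be the dimension, and choose admissible flows $\phi^{k,1},\dots,\phi^{k,d}$ supported in $U_k$ whose generators form a basis at $x_k$. The points $\phi^{k,1}_{t_1}\cdots\phi^{k,d}_{t_d}(x_k)$ with $|t_i|\leq\varepsilon_k$ form a neighbourhood $V_k$ of $x_k$. Applying the gluing property $d$ times gives \ref{F2}.

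The group \ref{case:Flat} is attracting because it contains the contraction $x\mapsto(1-e^{-1/|x|^2})x$. In case \ref{case:Symp}, the compactness of the unit sphere gives a finite set $\Sigma$ of linear symplectic maps such that every non-zero vector is shortened by a factor of at least $2$ by one of them.

In case \ref{case:Ends}, the manifold $M$ has covering dimension $d$. By Ostrand's theorem \cite[Theorem 3.2.4]{Engelking}, it has a locally finite cover by relatively compact open subsets of charts that is a union of $d+1$ families of pairwise disjoint sets. Shrink it to a cover by compact sets. Cover each of these, inside the corresponding open set, by slightly enlarged cubes of a fine grid, and colour the cubes by their family and the parities of their coordinates. We get a locally finite cover of $M$ by relatively compact open coordinate cubes, with finitely many colours, in which cubes of the same colour are disjoint.

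The intersection graph of this cover is infinite, connected and locally finite. Exhaust it by finite sets $\emptyset=F_0\subseteq F_1\subseteq\cdots$ whose complements have only infinite components. For a cube $Q\in F_{m+1}\setminus F_m$, let $s(Q)$ be the next cube on a shortest path from $Q$ to the complement of $F_{m+1}$ among those avoiding $F_m$. The cubes $s^j(Q)$ avoid $F_m$ and tend to infinity. Pick $c_Q\in Q\cap s(Q)$, and let $g_Q$ be the time-one map of the vector field $\beta(x)(c_Q-x)$, where $\beta\geq0$ is smooth in the chart of $Q$ and positive exactly on $Q$. Under iteration of $g_Q$, every point of $Q$ stays in $Q$ and eventually enters $s(Q)$. We can thus take for $\Sigma$ the products, one for each colour, of the maps $g_Q$.
\end{proof}

To improve the regularity of the conjugating germ, we follow Filipkiewicz \cite{Filipkiewicz} in using the Bochner--Montgomery theorem \cite[Section 5.2]{MontgomeryZippin}: \emph{for $1\leq s\leq\infty$, a continuous action of a Lie group on a smooth manifold by $C^s$ diffeomorphisms is given by a $C^s$ map.}

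\begin{lemma}\label{lemma:Smooth}
Let $\Gamma$ be a basic group, let $\Y\setminus\{o\}$ be a smooth manifold, and let $s\geq1$. Let $h$ be a germ of homeomorphism from $\X$ to $\Y$ such that every element of $h\Gamma h^{-1}$ is a $C^s$ diffeomorphism away from $o$. Given a null sequence $(x_k)$ in $\X$ and a chart around each $x_k$, the map $h$ is $C^s$ near $x_k$ in this chart for almost all $k$. In particular, if $\X\setminus\{o\}$ is smooth, then $h$ is $C^s$ on a punctured neighbourhood of $o$.
\end{lemma}
\begin{proof}
Take flows $\phi^{k,i}$ in the given charts as in the previous proof. The times $t$ for which $h\phi^{k,i}_th^{-1}$ is a $C^s$ diffeomorphism form a subgroup of $\RR$. If, for some $i$, this subgroup were proper for infinitely many $k$, we could choose times $t_k$ outside of it with $|t_k|\leq\varepsilon_k$. The gluing property would then contradict our assumption on $h$. So, for almost all $k$, the flows $h\phi^{k,i}h^{-1}$ act by $C^s$ diffeomorphisms, and are therefore jointly $C^s$. It follows that $h(\phi^{k,1}_{t_1}\cdots\phi^{k,d}_{t_d}(x_k))$ is a $C^s$ function of $(t_1,\dots,t_d)$, and these are smooth coordinates near $x_k$.
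\end{proof}

Let $\G^r(M)$ be the group of all germs of homeomorphisms of $M\cup\{o\}$ that are $C^r$ diffeomorphisms away from $o$. We say that a group of germs is \emph{of class $r$} if it is $\Diff^r(\RR^n,0)$, or if it lies between $\Diff^r(M)/\Diff^r_c(M)$ and $\G^r(M)$ for some connected non-compact $M$.

\begin{prop}\label{prop:Class}
Let $\varphi\colon\Gamma\to\Delta$ be an isomorphism between groups of germs of classes $r$ and $s$. Then $r=s$, and $\varphi$ is the conjugation by a unique germ of homeomorphism $h$, which is a $C^r$ diffeomorphism away from $o$.
\end{prop}
\begin{proof}
Theorem \ref{thm:Main} and Lemma \ref{lemma:Basic} provide $h$, and the two manifolds have the same dimension by invariance of domain. Suppose that $r<s$. By Lemma \ref{lemma:Smooth} and Sard's theorem, there are disjoint coordinate balls $U_k$ converging to $o$ on which $h$ is a $C^s$ diffeomorphism onto its image. Choose $C^r$ diffeomorphisms $g_k$, compactly supported in $U_k$, that are not $C^{r+1}$ and are so close to the identity in the $C^r$ topology that $g=\prod_kg_k$ belongs to $\Gamma$. Then $hgh^{-1}$ is not $C^s$ on any punctured neighbourhood of $o$, which is absurd. By symmetry, $r=s$. If $r\geq1$, we conclude by applying Lemma \ref{lemma:Smooth} to $h$ and to $h^{-1}$.
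\end{proof}

\subsection{Germs of diffeomorphisms}
Since our hypotheses pass to larger groups, Theorem \ref{thm:Main} and Lemma \ref{lemma:Basic} give the following statement. It covers, for example, the groups of bi-Lipschitz, bi-H\"older and quasiconformal germs.

\begin{cor}
Let $\Gamma$ and $\Delta$ be any groups of germs of homeomorphisms of $(\RR^n,0)$ and $(\RR^m,0)$ that contain the flat germs. Then every isomorphism $\Gamma\to\Delta$ is the conjugation by a germ of homeomorphism.
\end{cor}

For Corollary \ref{cor:Diff}, what is left is the regularity of $h$ at the origin. We will use the following case of Sternberg's theorem \cite{Sternberg}: \emph{if $2\leq r\leq\infty$ and $g\in\Diff^r(\RR^n,0)$ has derivative $\lambda I$ with $0<|\lambda|<1$, then $g$ is conjugate to $\lambda I$ in $\Diff^r(\RR^n,0)$.}

\begin{proof}[Proof of Corollary \ref{cor:Diff}]
By Proposition \ref{prop:Class}, we have $n=m$ and $r=s$, and $\varphi$ is the conjugation by a germ $h$ that is a $C^r$ diffeomorphism away from $0$. This settles the case $r=0$. Write $\Gamma=\Diff^r(\RR^n,0)$.

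Let $r=1$. Set $\ell(x)=\log(1/|x|)$ and $h(x)=\ell(x)x$. As $x\to0$, we have $Dh(x)=\ell(x)(I+o(1))$ and $\ell(h(x))/\ell(x)\to1$, and also $\ell(g(x))/\ell(x)\to1$ for each $g\in\Gamma$. By the chain rule, the derivatives of $hgh^{-1}$ and of $h^{-1}gh$ tend to $Dg(0)$ at the origin, so these germs are $C^1$. Thus $h$ normalises $\Gamma$. As $h\notin\Gamma$, the uniqueness in Theorem \ref{thm:Main} shows that the resulting automorphism is not inner.

Now let $r\geq2$, and set $t=\frac12I$ and $A=D(hth^{-1})(0)$. If $g\in\Gamma$ has derivative $I$, then $gt$ is conjugate to $t$, so $g$ is a commutator (compare \cite{CerveauDeserti}). Since $\SL_n(\RR)$ is the derived subgroup of $\GL_n(\RR)$, it follows that $[\Gamma,\Gamma]$ consists of the germs whose derivative has determinant $1$. As $t^2\notin[\Gamma,\Gamma]$, we obtain $|\det A|\neq1$.

Next, we show that $A$ is scalar. An involution $\tau\in\Gamma$ is conjugate to its derivative, by the germ $\frac12(I+D\tau(0)\circ\tau)$. Apply this to the conjugates by $h$ of the $n$ coordinate reflections and of their products. Comparing the dimensions of fixed sets, we see that the derivatives of the conjugated reflections are $n$ distinct commuting reflections. They are thus the coordinate reflections in some basis, and $A$ is diagonal in this basis because it commutes with them. The derivatives of the conjugates of the permutation matrices commute with $A$ and permute the axes of this basis transitively. Hence $A=\lambda I$. We have $|\lambda|\neq1$, and $hth^{-1}$ is a topological contraction, so $|\lambda|<1$.

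After composing $h$ with an element of $\Gamma$, we may assume that $hth^{-1}=\lambda I$. It now suffices to prove that $h$ is linear. A germ $g\in\Gamma$ commuting with a scalar contraction $\mu I$ satisfies $g(x)=\lim_k\mu^{-k}g(\mu^kx)=Dg(0)x$. So the centralisers of $t$ and of $\lambda I$ in $\Gamma$ are both equal to $\GL_n(\RR)$, and $h$ induces an automorphism $\alpha$ of $\GL_n(\RR)$. The formula $h(x)=\lambda^{-k}h(2^{-k}x)$ extends $h$ to a homeomorphism of $\RR^n$, and $hB=\alpha(B)h$ holds everywhere, for all $B\in\GL_n(\RR)$.

Suppose that $n\geq2$, and let $u,v$ be linearly independent vectors. Choose a linear form $\xi$ with $\xi(u)=0$ and $\xi(v)=1$, and set $B_a(x)=x+a\xi(x)u$ for $a\in\RR$. For $a\neq0$, the fixed space of $\alpha(B_a)$ is $h(\ker\xi)$, which must be a hyperplane $\ker\xi'$. As $\alpha$ preserves $\SL_n(\RR)$, we get $\alpha(B_a)(y)=y+\xi'(y)w(a)$ with $w(a)\in\ker\xi'$, and $w$ is additive. Hence
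\[h(v+au)-h(v)=\xi'(h(v))\,w(a)\]
is a continuous additive function of $a$, and so it is linear. Thus $h$ is affine on every line that avoids the origin, and by continuity on every line. It is therefore linear.

Suppose that $n=1$, and normalise $h$ so that $h(1)=1$. Then $h$ is a multiplicative homeomorphism of $\RR$, so $h(x)=\operatorname{sgn}(x)|x|^a$ for some $a>0$. For $y>0$, the conjugate of $x\mapsto x+x^2$ by $h$ is
\[y\mapsto y(1+y^{1/a})^a=y+ay^{1+1/a}(1+o(1)).\]
This germ is $C^2$, so $a\leq1$. The same argument for $h^{-1}$ gives $a\geq1$.
\end{proof}

\subsection{Germs of symplectomorphisms}
Here the regularity at the origin comes from a theorem of Joris \cite{Joris}: \emph{a real function on an open subset of a Euclidean space is smooth as soon as its square and its cube are smooth.}

\begin{cor}
If $\varphi\colon\Symp(\RR^{2n},0)\to\Symp(\RR^{2m},0)$ is an isomorphism, then $n=m$ and $\varphi$ is the conjugation by a germ of smooth diffeomorphism $h$ with $h^*\omega=c\,\omega$ for some $c\in\RR^*$. The outer automorphism group of $\Symp(\RR^{2n},0)$ is isomorphic to $\RR^*$.
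\end{cor}
\begin{proof}
By Theorem \ref{thm:Main} and Lemmas \ref{lemma:Basic} and \ref{lemma:Smooth}, $\varphi$ is the conjugation by a germ $h$ that is a smooth diffeomorphism away from $0$, and so $n=m$. Every symplectic germ preserves the form $\eta=h^*\omega$ near $0$.

The Hamiltonian flows supported in a ball generate a group that is transitive on the symplectic frames of this ball. So, if $\eta$ is not a constant multiple of $\omega$ on some ball, then one of these flows fails to preserve $\eta$, and does so at arbitrarily small times. By the gluing property, this cannot happen on a sequence of disjoint balls converging to $0$. As punctured balls are connected, we get $\eta=c\,\omega$ on a punctured ball $N$, for a constant $c\neq0$.

Let $H$ be a smooth function, compactly supported in $N\cup\{0\}$, with $dH(0)=0$, and let $\phi_t$ be its Hamiltonian flow. Each map $h\phi_th^{-1}$ is smooth away from $0$, and it is smooth near $0$ because its germ is $\varphi(\phi_t)$. By the Bochner--Montgomery theorem, the flow $h\phi_th^{-1}$ has a smooth generator. Away from $0$, this generator is the Hamiltonian vector field of $cH\circ h^{-1}$. Hence $d(H\circ h^{-1})$ extends smoothly across $0$, and $H\circ h^{-1}$ is smooth. Taking $H$ equal to $x_i^2$ and then to $x_i^3$ near $0$, we see from Joris's theorem that $h^{-1}$ is smooth. By symmetry, so is $h$.

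Conversely, every such $h$ normalises $\Symp(\RR^{2n},0)$, and every $c\in\RR^*$ is attained by a linear map. The last assertion then follows from the uniqueness of $h$.
\end{proof}

\subsection{Open manifolds}
Corollary \ref{cor:Ends} is a special case of Proposition \ref{prop:Class}. For the groups of all germs at infinity, the same proposition yields a complete classification.

\begin{cor}
Let $M$ and $N$ be connected non-compact manifolds. Then $\G^r(M)\cong\G^s(N)$ if and only if $r=s$ and the germs of $M$ and $N$ at infinity are $C^r$ diffeomorphic. Every automorphism of $\G^r(M)$ is inner.
\end{cor}

\begin{example}
Taubes \cite{Taubes} showed that there are uncountably many pairwise non-diffeomorphic smooth manifolds $R$ homeomorphic to $\RR^4$. Only countably many of them can have the same germ at infinity as a given one $R_0$. Indeed, each of these is obtained by gluing a compact manifold to the complement of a member of a fixed exhaustion of $R_0$ by compact submanifolds, and there are countably many compact smooth manifolds and isotopy classes of gluing maps. By Corollary \ref{cor:Ends}, the groups $\Diff^\infty(R)/\Diff^\infty_c(R)$ therefore fall into uncountably many isomorphism classes, although the groups $\Homeo(R)/\Homeo_c(R)$ are all isomorphic.
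\end{example}

\subsection{Reduced powers}
Our last example is a flexible group whose elements cannot move points towards $o$. It shows that Theorem \ref{thm:Main} cannot be proved in ZFC for all flexible groups.

\begin{prop}\label{prop:CH}
Let $\X$ be the one-point compactification of $\NN\times S^1$, and let
\[\Gamma=\prod_{\NN}\Homeo(S^1)\Big/\bigoplus_{\NN}\Homeo(S^1)\]
be seen as a group of germs at infinity. Then $\Gamma$ is flexible. Under the continuum hypothesis, it has automorphisms that are not induced by any germ of homeomorphism.
\end{prop}
\begin{proof}
Flexibility is checked as in Lemma \ref{lemma:Basic}. By a theorem of J\'onsson and Olin \cite{JonssonOlin}, a reduced power modulo the cofinite filter on $\NN$ is $\aleph_1$-saturated. Under the continuum hypothesis, $\Gamma$ has cardinality $\aleph_1$, so it is saturated and has $2^{\aleph_1}$ automorphisms. On the other hand, $\X$ has only $2^{\aleph_0}=\aleph_1$ germs of homeomorphisms.
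\end{proof}

\end{document}
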